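\documentclass{amsart}
\usepackage{amssymb}
\title{The $n!$ Theorem over the Integers\\ and Modular Weyl Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{prp}{Proposition}
\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cnj}{Conjecture}
\newtheorem{crl}{Corollary}

\def \kk {\Bbbk}
\def \ZZ {{\mathbb Z}}
\def \QQ {{\mathbb Q}}
\def \RR {{\mathbb R}}
\def \FF {{\mathbb F}}
\def \AA {{\mathbb A}}
\def \co {{\mathcal O}}
\def \cp {{\mathcal P}}
\def \cm {{\mathcal M}}
\def \ca {{\mathcal A}}
\def \gl {{\mathfrak{gl}}}
\def \alt {{\rm Alt}}
\def \sgn {{\rm sgn}}
\def \gr {{\rm gr}\,}
\def \dr {{\rm DR}}

\begin{document}
\def\theenumi{\roman{enumi}}
\def\labelenumi{(\theenumi)}

\begin{abstract}
Fusion products and Weyl modules over two-dimensional currents are governed by the
$n!$ and $(n+1)^{n-1}$ theorems of M.~Haiman. We study both over a field of
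arbitrary characteristic $p$. By a toric degeneration and a noncommutative
deformation we

1) prove that the isospectral Hilbert scheme of the plane is Gorenstein for every $p$;

2) deduce the $n!$ theorem over the integers;

3) show that the diagonal coinvariants have dimension $(n+1)^{n-1}$ for $p>n$, but
$n^n$ for $p=n$, and find the characters of the corresponding Weyl modules.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about modules over currents in two variables when the ground field $\kk$
has positive characteristic.

Take $n$ distinct points of an affine space and the tensor product of the vector
representations of $\gl_n$ evaluated at these points. Its subspace of weight
$(1,\dots,1)$ is the ring of functions on the orbit of the $n$-tuple under the symmetric
group $\Sigma_n$. When the points collide we get a limit module, the {\em fusion product}.
All such limits are quotients of one universal module, the {\em local Weyl module}.

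On the line both constructions give the classical coinvariant algebra in this weight.
That algebra is a free $\ZZ$-module of rank $n!$, so the characteristic plays no role.
On the plane the two constructions differ. Feigin and Loktev \cite{FL1}, \cite{FL2}
related each of them to a theorem of M.~Haiman in characteristic zero. Let us recall
these theorems and say what becomes of them.

\medskip

\noindent {\bf Fusion products.}
The limit of the orbit depends on the way the points collide. The $n!$ theorem \cite{H1}
says that it depends only on the limit point in the Hilbert scheme $H_n$ of the plane,
and that it is Gorenstein. In other words, the {\em isospectral Hilbert scheme} $X_n$ is
flat over $H_n$ with Gorenstein fibers. The elementary form of this statement was conjectured in
\cite{GH}. For a Young diagram $\mu=\{(a_1,b_1),\dots,(a_n,b_n)\}$ set
$$\Delta_\mu=\det\left(x_i^{a_k}y_i^{b_k}\right)_{i,k=1}^n .$$
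Then the partial derivatives of $\Delta_\mu$ of all orders span a space of dimension $n!$.

In characteristic $p$ one has to replace derivatives by {\em contractions}. For monomials
$m$, $m'$ put $m\circ m'=m'/m$ if $m$ divides $m'$, and $m\circ m'=0$ otherwise. In
characteristic zero this only rescales the basis of monomials. Our main result
(Theorems~\ref{main} and~\ref{nfact}) is the following.

\medskip
{\em Over every field the scheme $X_n$ is Gorenstein and flat over $H_n$, and}
$$\dim\ \kk[x_1,\dots,x_n,y_1,\dots,y_n]\circ\Delta_\mu=n!.$$
{\em Equivalently, the integral contractions of $\Delta_\mu$ form a direct summand of
rank $n!$ in the polynomial ring over $\ZZ$.}
\medskip

For fixed $n$ and large $p$ this follows formally from \cite{H1}. As far as we know, it
was open for $p\le n$. Haiman proves his polygraph theorem over any ground ring, but he
passes from polygraphs to $X_n$ by averaging over symmetric groups. The later
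approaches use Hodge theory \cite{Gi}, \cite{Go}, quantization in large characteristic
\cite{BF}, or Hermitian metrics \cite{Gr}. Frobenius splitting is not a promising
substitute, since $X_n$ is not log canonical for $n\ge 9$ \cite{Sc}.

\medskip

\noindent {\bf Weyl modules.}
Here the subspace of weight $(1,\dots,1)$ is the ring $\dr_n$ of diagonal coinvariants.
In characteristic zero its dimension is $(n+1)^{n-1}$ \cite{H2}. Unlike the $n!$ theorem,
this statement does depend on $p$. We prove (Theorem~\ref{coinv}) that
$$\dim \dr_n=(n+1)^{n-1}\quad\mbox{for}\ p>n,\qquad\qquad
\dim \dr_n=n^n\quad\mbox{for}\ p=n.$$
For $p=n$ the parking functions are replaced by the square paths of \cite{LW}, and the
higher Catalan numbers of \cite{FL1} by the binomial coefficients $\binom{rp}{p}$.

We do not determine $\dr_n$ for $p<n$; there we only get the lower bound $n^n$ when $n$ is
a power of $p$. Also, for $p\le n$ we treat fusion products only in the weight $(1,\dots,1)$.

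\medskip

Our main tool is a degeneration of the symbolic Rees algebra of the union of diagonals in
$(\AA^2)^n$. We filter it by a convex function of the exponents of $x$. Modulo the
variables $y$, the associated graded space splits into $n!$ modules which come from translates of one
polyhedral cone. They are Cohen--Macaulay over any field by Hochster's theorem. This replaces both the
averaging and the induction through nested Hilbert schemes in \cite{H1}.

Filtrations of this kind are familiar from Coulomb branches \cite{BFN} and affine Springer
fibers \cite{CO}, \cite{K}. Modules attached to translates of a cone are the conic modules
of \cite{BG}. We use two substantial known results, stated as Theorems~\ref{poly}
and~\ref{hilb}: the polygraph theorem and one Hilbert series in characteristic zero.
For Weyl modules we add the deformation method of \cite{FL2}, with a quantum torus at a
root of unity in place of differential operators.

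The first section constructs the degeneration and proves the $n!$ theorem. The second
section applies the same filtration to diagonal coinvariants and then computes the
characters of Weyl modules.

\section{Degeneration of the isospectral Hilbert scheme}

\subsection{Notation}\label{nota}
Let $\kk$ be a field of characteristic $p\ge 0$. Our statements are not affected by
extensions of $\kk$, so we assume it algebraically closed. Let
$S=\kk[x,y]=\kk[x_1,\dots,x_n,y_1,\dots,y_n]$ with the diagonal action of $\Sigma_n$, let
$R=S^{\Sigma_n}$, and put $\alt f=\sum_w \sgn(w)\,wf$. We write $\lfloor a\rfloor$ for the
integer part of $a$ and $a_+$ for $\max(a,0)$.

For a set $D=\{m_1,\dots,m_n\}$ of monomials in two variables put
$\Delta_D=\det(m_k(x_i,y_i))$; it is defined up to sign. These determinants form a basis of the
$R$-module $A=\alt(S)$. Among them are the Vandermonde determinants $\Delta(x)$ and $\Delta(y)$.
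Let $A^d$ be the span of products of $d$ elements of $A$, with $A^0=R$. Introduce the ideals
$$J=AS,\qquad I_d=\bigcap_{i<j}(x_i-x_j,\ y_i-y_j)^d .$$
We get three graded domains
$$\ca=\bigoplus_{d\ge0}A^d\ \subset\ \bigoplus_{d\ge 0}J^d\ \subset\
\cm=\bigoplus_{d\ge 0}I_d .$$

Fix rational numbers $0<\theta_1<\dots<\theta_n<1$. For an exponent
$\lambda\in\ZZ_{\ge0}^n$ we always write $\zeta_i=\lambda_i+\theta_i$. No difference
$\zeta_i-\zeta_j$ with $i\ne j$ is an integer. Let $w=w_\lambda$ be the permutation with
$\zeta_{w(1)}>\dots>\zeta_{w(n)}$, and set
$$\omega(\lambda)=\sum_{i\le j}\max(\zeta_i,\zeta_j)=
\max_{u\in\Sigma_n}\ \sum_{a=1}^n (n+1-a)\,\zeta_{u(a)} .$$
The maximum is attained only at $u=w_\lambda$. The first expression shows the following.

\medskip
\noindent $(*)$ {\em If $\zeta_i+\zeta_j$ and the other coordinates are fixed, then $\omega$
is a strictly increasing function of $|\zeta_i-\zeta_j|$.}
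\medskip

The {\em leading form} of a polynomial $\sum_\lambda f_\lambda(y)x^\lambda$ is the sum of its
non-zero terms with the largest value of $\omega(\lambda)$. Finally, put
$$e_{ij}(d,\lambda)=\bigl(d-\lfloor|\zeta_i-\zeta_j|\rfloor\bigr)_+ .$$

\subsection{Preliminaries on Hilbert schemes}
The Hilbert scheme $H_n$ of $n$ points of $\AA^2$ is smooth and irreducible in every
characteristic \cite{Fo}. It is covered by the affine open sets $U_D$ of ideals $I$ such
that $D$ is a basis modulo $I$. The ring $\co(U_D)$ is generated by the coefficients which
express the other monomials through $D$. On the dense set of reduced subschemes these
coefficients are determined by the equations
\begin{equation}\label{cram}
m(x_i,y_i)=\sum_k c_k\, m_k(x_i,y_i),\qquad i=1\dots n .
\end{equation}
By Cramer's rule each $c_k$ is zero or has the form $\pm\Delta_{D'}/\Delta_D$. Conversely, any such
ratio is a determinant in these coefficients. Hence $\co(U_D)=\kk[A/\Delta_D]$. This ring contains
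$R$, and $H_n={\rm Proj}\,\ca$.

The isospectral Hilbert scheme $X_n$ is the closure in $H_n\times(\AA^2)^n$ of the set of
reduced subschemes with an ordering of their points. It is finite over $H_n$ of degree $n!$.
Let $\cp$ be the direct image of its structure sheaf. Then
$$\cp(U_D)=\co(U_D)[x,y]\subset \kk(x,y),\qquad X_n={\rm Proj}\,\bigoplus_d J^d .$$

Now we state the two known results. For $l\ge 0$ take new variables $a_j$, $b_j$,
$j=1\dots l$. Each function $\phi:\{1,\dots,l\}\to\{1,\dots,n\}$ gives the substitution
$(a_j,b_j)\mapsto(x_{\phi(j)},y_{\phi(j)})$. The {\em polygraph ring} $R(n,l)$ is the image
of the resulting map $S[a,b]\to\bigoplus_\phi S$.

\begin{thm}\label{poly} \cite[Theorem 4 and Section 4.12]{H1}
Over any field $R(n,l)$ is a free $\kk[y]$-module.
\end{thm}

\begin{thm}\label{hilb} \cite{K}, \cite{CM}
In characteristic zero the Hilbert series of $I_d$, with $q$ and $t$ counting the degrees in
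$x$ and $y$, is
$$\frac1{(1-t)^n}\sum_{\lambda\in\ZZ_{\ge0}^n}q^{|\lambda|}\,t^{\sum_{i<j}e_{ij}(d,\lambda)} .$$
\end{thm}

In \cite{K} the ideal $I_d$ is identified with the equivariant homology of the positive part of an
affine Springer fiber, and the terms of the sum are the cells of the paving from \cite{GKM}.
Alternatively, one can combine the equality $J^d=I_d$ and the character of $J^d$
(\cite{H1}, \cite{H2}) with the formula for powers of $\nabla$ in \cite{CM}.

\subsection{Leading forms}
For $w=w_\lambda$ introduce the polynomial
$$\Delta_{d,\lambda}=\sgn(w)^d\prod_{a<b}\left(y_{w(a)}-y_{w(b)}\right)^{e_{w(a)w(b)}(d,\lambda)} .$$

\begin{prp}\label{basis}
Over any field the ideal $I_d$ is a free $\kk[y]$-module with a basis
$\{m_{d,\lambda}\}$, $\lambda\in\ZZ^n_{\ge0}$, such that the leading form of $m_{d,\lambda}$ is
$\Delta_{d,\lambda}\,x^\lambda$.
\end{prp}

\begin{proof}
Let $f_\lambda(y)x^\lambda$ be a term of the leading form of some $f\in I_d$. First we show that
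$\Delta_{d,\lambda}$ divides $f_\lambda$. Take a pair $i,j$ with $\delta=\zeta_i-\zeta_j>0$.
The ideal $(x_i-x_j,y_i-y_j)^d$ is homogeneous with respect to the total degree in $x_i,x_j$
and to the degree in each of the other variables $x_l$. So it contains the homogeneous component
of $f$ that includes our term.

The monomials of this component are $x^\lambda s^k$, where $s=x_j/x_i$. By $(*)$ and the maximality of
$\omega(\lambda)$ we have $|\delta-2k|\le\delta$, that is, $0\le k\le\lfloor\delta\rfloor$.
Thus the component is $x^\lambda h(y,s)$, where $h$ is a polynomial of degree at most
$\lfloor\delta\rfloor$ in $s$ and $h(y,0)=f_\lambda$. Inverting the variables $x$ we see that
$h\in(s-1,\,y_i-y_j)^d$. So in the expansion
$$h=\sum_{k\le\lfloor\delta\rfloor}h_k(y)(s-1)^k$$
the coefficient $h_k$ is divisible by $(y_i-y_j)^{(d-k)_+}$. Setting $s=0$ we find that
$f_\lambda$ is divisible by $(y_i-y_j)^{e_{ij}(d,\lambda)}$. The forms $y_i-y_j$, $i<j$, are
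pairwise non-proportional over any field, so $\Delta_{d,\lambda}$ divides $f_\lambda$.

Therefore the span of the leading forms of $I_d$ lies in
$\bigoplus_\lambda\kk[y]\,\Delta_{d,\lambda}x^\lambda$. This span has the same Hilbert series as $I_d$,
and the direct sum has the Hilbert series of Theorem~\ref{hilb}.

On the other hand, $I_d$ is the kernel of the map
$$S\to\bigoplus_{i<j}S/(x_i-x_j,y_i-y_j)^d,$$
which in each bidegree comes from a map of free $\ZZ$-modules of finite rank. So in each bidegree
$I_d$ is at least as large over $\kk$ as over $\QQ$. By Theorem~\ref{hilb} our inclusion is an
equality. Choose $m_{d,\lambda}\in I_d$ with the required leading forms. They form a basis by
induction on $\omega$.
\end{proof}

Now we construct elements of $\ca$ which act on this basis in a simple way.

\begin{lmm}\label{rel}
For any $d\ge0$ and any partition $\nu=(\nu_1\ge\dots\ge\nu_n\ge0)$ there exists $r_{d,\nu}\in A^d$ such that
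\begin{enumerate}
\item all exponents of $x$ in $r_{d,\nu}$ lie in the convex hull of the orbit $\Sigma_n\nu$;
\item the coefficient of $x^\nu$ is $\prod_{a<b}(y_a-y_b)^{(d-\nu_a+\nu_b)_+}$.
\end{enumerate}
\end{lmm}

\begin{proof}
For $d=0$ take the monomial symmetric polynomial in $x$. For $d=1$ take $\pm\Delta_D$, where $D$
contains $x^i,x^iy,\dots,x^iy^{k-1}$ whenever $i$ occurs exactly $k$ times in $\nu$.

In general consider the partitions $\nu^{(c)}$ with parts $\lfloor(\nu_a+c)/d\rfloor$, $c=0\dots d-1$,
and put $r_{d,\nu}=\prod_c r_{1,\nu^{(c)}}$. We have $\nu=\sum_c\nu^{(c)}$, and this gives (i).
The linear function $\|\nu\|=\sum_a(n+1-a)\nu_a$ attains its maximum on $\Sigma_n\nu^{(c)}$ only at
$\nu^{(c)}$. So the coefficient of $x^\nu$ is the product of the coefficients of $x^{\nu^{(c)}}$.
For $a<b$ the equality $\nu^{(c)}_a=\nu^{(c)}_b$ holds for exactly $(d-\nu_a+\nu_b)_+$ values of $c$,
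and this gives (ii).
\end{proof}

Let $w\nu$ denote the vector with the entry $\nu_a$ in position $w(a)$.

\begin{prp}\label{mult}
Let $w=w_\lambda$ and $\lambda'=\lambda+w\nu$. Then $w_{\lambda'}=w$,
$\omega(\lambda')=\omega(\lambda)+\|\nu\|$, and
$$r_{d',\nu}\cdot m_{d,\lambda}=
\prod_{a<b}\left(y_{w(a)}-y_{w(b)}\right)^{g_{ab}}\cdot m_{d+d',\lambda'}
+\mbox{\rm terms with smaller }\omega,$$
where
$$g_{ab}=(d'-\nu_a+\nu_b)_+ + e_{w(a)w(b)}(d,\lambda)-e_{w(a)w(b)}(d+d',\lambda')\ \ge 0 .$$
\end{prp}

\begin{proof}
The first two statements are clear. Let $\kappa$ be an exponent of $x$ in $r_{d',\nu}$. For any
$u\in\Sigma_n$ we have
$$\sum_a(n+1-a)\,(\zeta_{u(a)}+\kappa_{u(a)})\le\omega(\lambda)+\|\nu\|,$$
with equality only for $u=w$ and $\kappa=w\nu$. The same inequality for the other exponents of
$m_{d,\lambda}$ shows that they contribute only terms with smaller $\omega$. So the leading form of the product
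is a multiple of $x^{\lambda'}$.

As $w\,r_{d',\nu}=\sgn(w)^{d'}r_{d',\nu}$, the coefficient of $x^{w\nu}$ in $r_{d',\nu}$ is
$$\sgn(w)^{d'}\prod_{a<b}\left(y_{w(a)}-y_{w(b)}\right)^{(d'-\nu_a+\nu_b)_+} .$$
Multiplying by $\Delta_{d,\lambda}$ we obtain the formula. Finally, $g_{ab}$ has the form
$\alpha_++\beta_+-(\alpha+\beta)_+$, so it is non-negative.
\end{proof}

\subsection{Toric degeneration}
The numbers $g_{ab}$ also describe addition in a polyhedral cone. Let $N=1+n+\binom n2$. Consider the
pointed rational cone $C\subset\RR^N$ of points $(d,\nu,e)$ such that
$$d\ge0,\qquad \nu_1\ge\dots\ge\nu_n\ge0,\qquad
e_{ab}\ge0,\quad e_{ab}\ge d-\nu_a+\nu_b\quad(a<b).$$
Let $T=\kk[C\cap\ZZ^N]$, and let $\tau_{ab}\in T$ correspond to the unit vector of the coordinate $e_{ab}$.
For $w\in\Sigma_n$ define the $T$-module $T_w$ as the span of the points of $C$ in the coset
$$(0,\theta_{w(1)},\dots,\theta_{w(n)},0)+\ZZ^N .$$
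Let $\overline T$ and $\overline T_w$ be the quotients of $T$ and $T_w$ by all $\tau_{ab}$. The algebra
$\overline T$ has a basis $[d,\nu]$, given by the integer points with the smallest possible $e$. It is
positively graded by $\deg[d,\nu]=d+\|\nu\|$.

\begin{lmm}\label{conic}
The algebra $\overline T$ has dimension $n+1$, and each $\overline T_w$ is a finitely generated
Cohen--Macaulay $\overline T$-module of dimension $n+1$.
\end{lmm}

\begin{proof}
Let $k$ be a common denominator of the numbers $\theta_i$. The ring $\kk[C\cap\frac1k\ZZ^N]$ is finite
over $T$. It is a normal affine semigroup ring, so it is Cohen--Macaulay over any field \cite{Ho}.
As a $T$-module it is the direct sum of its parts supported on the cosets of $\ZZ^N$. Hence the summand $T_w$
is a finitely generated Cohen--Macaulay $T$-module of dimension $N$.

Both $T$ and $T_w$ are free over $\kk[\tau]$, with a basis given by the points with the smallest possible $e$.
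So the $\binom n2$ elements $\tau_{ab}$ form a regular sequence on them, and the lemma follows.
\end{proof}

\begin{thm}\label{cmr}
Over any field the algebra $\cm=\bigoplus_d I_d$ is finitely generated and Cohen--Macaulay.
\end{thm}

\begin{proof}
Put $\overline\cm=\cm/(y_1,\dots,y_n)\cm$. By Proposition~\ref{basis} the images of $m_{d,\lambda}$ form
a basis of $\overline\cm$. Filter $\overline\cm$ by giving this basis vector the degree $d+\omega(\lambda)$.
By Proposition~\ref{mult}, multiplication by $r_{d',\nu}$ raises the degree by at most $d'+\|\nu\|$. The induced
operator on $\gr\overline\cm$ sends $m_{d,\lambda}$ to $m_{d+d',\lambda'}$ if all $g_{ab}$ vanish, and to
zero otherwise.

Let us compare this with $\overline T_w$. For an integer $e$ the inequality $e\ge d-\delta$ is equivalent to
$e\ge d-\lfloor\delta\rfloor$. So the basis of $T_w$ consists of the points
$(d,\zeta_{w(1)},\dots,\zeta_{w(n)},e)$ with
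$$\lambda\in\ZZ_{\ge0}^n,\qquad w_\lambda=w,\qquad e_{ab}\ge e_{w(a)w(b)}(d,\lambda).$$
Thus $\overline T_w$ has a basis $[d,\lambda]$ indexed by the pairs with $w_\lambda=w$. Adding the points
of $C$ which represent $[d',\nu]$ and $[d,\lambda]$, we get the point representing $[d+d',\lambda']$ shifted by
$g_{ab}$ in each coordinate $e_{ab}$. So the two multiplication rules agree:
$$\gr\overline\cm\ \cong\ \bigoplus_{w\in\Sigma_n}\overline T_w ,$$
and $r_{d',\nu}$ acts as $[d',\nu]$.

Choose a homogeneous system of parameters $\xi_0,\dots,\xi_n$ in $\overline T$. By Lemma~\ref{conic} the direct
sum is a free $\kk[\xi_0,\dots,\xi_n]$-module of finite rank. Replace each $[d,\nu]$ in $\xi_i$ by $r_{d,\nu}$.
We get elements $\tilde\xi_i\in\cm$ which induce $\xi_i$ on $\gr\overline\cm$. The filtration is exhaustive
with finite-dimensional terms. Therefore $\overline\cm$ is a free module of finite rank over the
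polynomial ring in $\tilde\xi_0,\dots,\tilde\xi_n$. In particular it is a finitely generated Cohen--Macaulay
algebra.

Finally, $\cm$ is positively graded by the sum of $d$ and the polynomial degree, and $y_1,\dots,y_n$ is
a homogeneous regular sequence in $\cm$ by Proposition~\ref{basis}. So both properties pass from
$\overline\cm$ to $\cm$.
\end{proof}

\subsection{Back to the Hilbert scheme}
It remains to identify ${\rm Proj}\,\cm$ with $X_n$. In characteristic zero $J^d$ is a direct summand of
$R(n,nd)$. We do not need such a splitting, because we only have to compare the two algebras on each chart.

\begin{lmm}\label{loc}
Let $\mathfrak p\subset\kk[y]$ be a prime ideal of height at most one. After localization at $\mathfrak p$
we have $J=(x_i-x_j,y_i-y_j)$ if $\mathfrak p=(y_i-y_j)$, and $J=(1)$ if $\mathfrak p$ is not of this form.
In both cases $J^d=I_d$ after localization.
\end{lmm}

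\begin{proof}
In the second case $\Delta(y)\in J$ is a unit. In the first case $\Delta(y)$ is a unit times $y_i-y_j$. For
$D=\{1,y,\dots,y^{n-2},x\}$ the determinant $\Delta_D$ is congruent modulo $y_i-y_j$ to a unit times $x_i-x_j$.
Together with $J^d\subset I_d$ this gives all the statements.
\end{proof}

\begin{prp}\label{gen}
For any $D$ and any $g\in I_d$ we have $g/\Delta_D^d\in\cp(U_D)$. Consequently $\cp(U_D)$ is the degree zero part of
$\cm[\Delta_D^{-1}]$.
\end{prp}

\begin{proof}
Take $l=nd$ and split the pairs $(a_j,b_j)$ into $d$ groups of $n$. Then a function $\phi$ is a collection of $d$
maps from $\{1,\dots,n\}$ to itself. Let $\epsilon(\phi)$ be the product of their signs if all of them are
bijective, and zero otherwise. We regard $\epsilon$ as an element of $\bigoplus_\phi S$.

Let $G_{D_1,\dots,D_d}(a,b)$ be the product of the determinants $\Delta_{D_c}$ taken in the successive groups of
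variables. Its image in $\bigoplus_\phi S$ is $\Delta_{D_1}\cdots\Delta_{D_d}\,\epsilon$. Hence
$J^d\epsilon\subset R(n,l)$. By Lemma~\ref{loc} the element $g\epsilon$ belongs to the localization of $R(n,l)$
at every prime of height one of $\kk[y]$. A free $\kk[y]$-module is the intersection of these localizations.
So Theorem~\ref{poly} gives a polynomial $G\in S[a,b]$ with image $g\epsilon$.

Let $D=\{m_1,\dots,m_n\}$. Using \eqref{cram} we can replace $G$, without changing its values, by a combination of
the $n^l$ products $\prod_j m_{k_j}(a_j,b_j)$ with coefficients in $\co(U_D)[x,y]=\cp(U_D)$. The polynomial
$g\,\Delta_D^{-d}\,G_{D,\dots,D}$ is another combination of these products, with coefficients in $\kk(x,y)$, and it has the
same values. The matrix of values of the products is a tensor power of the invertible matrix $(m_k(x_i,y_i))$.
So the two combinations coincide. The non-zero coefficients of $G_{D,\dots,D}$ are $\pm1$, hence
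$g/\Delta_D^d\in\cp(U_D)$.

The opposite inclusion in the last statement follows from $J^d\subset I_d$.
\end{proof}

On $\cp(U_D)$ consider the $\co(U_D)$-bilinear form
\begin{equation}\label{form}
\langle f,g\rangle=\alt(fg)/\Delta_D\ \in\co(U_D).
\end{equation}
On the intersection of two charts the two forms differ by a unit.

\begin{thm}\label{main}
Over any field the sheaf $\cp$ is locally free of rank $n!$, and the form \eqref{form} is perfect.
So $X_n$ is flat over $H_n$ with Gorenstein fibers, and $X_n$ is Gorenstein.
\end{thm}

\begin{proof}
By Theorem~\ref{cmr} and Proposition~\ref{gen} the domain $\cp(U_D)$ is Cohen--Macaulay. It is a finite
extension of the regular ring $\co(U_D)$, so it is locally free. The rank is the degree $n!$.

Let $U_x$ and $U_y$ be the charts with $\Delta_D=\Delta(x)$ and $\Delta_D=\Delta(y)$. On $U_x$ we have
$y_i=\sum_{k<n}c_kx_i^k$, and
$$\co(U_x)=\kk[x]^{\Sigma_n}[c_0,\dots,c_{n-1}],\qquad \cp(U_x)=\kk[x][c_0,\dots,c_{n-1}].$$
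Here \eqref{form} is given by the top divided difference on $\kk[x]$. This form is perfect already over $\ZZ$
\cite{D}. The same holds on $U_y$. The degeneracy locus of a form on a vector bundle is the zero locus of its
determinant. So it suffices to show that the generic point of any prime divisor $Z\subset X_n$ lies over $U_x\cup U_y$.

By Propositions~\ref{basis} and~\ref{gen} the scheme $X_n$ is flat over $\kk[y]$. So the generic point of $Z$
lies over a prime $\mathfrak p$ of height at most one. If $\Delta(y)\notin\mathfrak p$, then this point lies
over $U_y$. Otherwise $\mathfrak p=(y_i-y_j)$. By Lemma~\ref{loc}, after localization at $\mathfrak p$ the scheme $X_n$ is the
blow-up of the ideal $(x_i-x_j,y_i-y_j)$. Its part that does not lie over $U_y$ is the proper transform of the hyperplane
$y_i=y_j$. At the generic point of this transform $\Delta(x)\ne0$, so that point lies over $U_x$.

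Thus every fiber of $\cp$ is an algebra with a non-degenerate invariant form, that is, a Gorenstein algebra.
As $H_n$ is smooth, $X_n$ is Gorenstein too.
\end{proof}

By flatness we get the statement about fusion products from the introduction.

\begin{crl}
Consider a one-parameter family of $n$-tuples of distinct points of the plane, in any characteristic, with a limit
$I\in H_n$. Then the flat limit of their $\Sigma_n$-orbits in $(\AA^2)^n$ is the fiber of $X_n$ over $I$.
In particular it is Gorenstein and depends only on $I$.
\end{crl}

\subsection{Garsia--Haiman modules}
We identify a Young diagram $\mu$ of size $n$ with the corresponding set of monomials.

\begin{thm}\label{nfact}
Over any field $\dim S\circ\Delta_\mu=n!$. The subgroup $\ZZ[x,y]\circ\Delta_\mu$ is a direct summand of
$\ZZ[x,y]$ of rank $n!$.
\end{thm}

\begin{proof}
Let $I_\mu\in U_\mu$ be the ideal spanned by the monomials outside $\mu$, and let $P_\mu$ be the fiber of $\cp$
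at this point. It is a quotient of $S$ of dimension $n!$.

For $D\ne\mu$ the function $\Delta_D/\Delta_\mu$ vanishes at $I_\mu$, since $D$ contains an element of $I_\mu$.
Hence the value of $\alt(f)/\Delta_\mu$ at $I_\mu$ is the coefficient of $\Delta_\mu$ in the expansion of
$\alt(f)$ in the basis $\{\Delta_D\}$. This coefficient is the constant term of $f\circ\Delta_\mu$.

By Theorem~\ref{main} a polynomial $f$ vanishes in $P_\mu$ if and only if $(fg)\circ\Delta_\mu$ has no constant
term for every $g\in S$. This means that $f\circ\Delta_\mu=0$. So $S\circ\Delta_\mu\cong P_\mu$.

Thus the integer matrix of the map $f\mapsto f\circ\Delta_\mu$ has rank $n!$ over $\QQ$ and modulo every prime.
So all its non-zero elementary divisors are equal to $1$.
\end{proof}

In particular $S\circ\Delta_\mu$ is the reduction of a lattice in the classical Garsia--Haiman module. Its
bigraded Brauer character is therefore given by the modified Macdonald polynomial, as in \cite{H1}.

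\section{Modular Weyl modules}

\subsection{Diagonal coinvariants}
Let $R_+\subset R$ be the ideal of invariants without constant term, and let $\dr_n=S/R_+S$. The ring $R$ is
spanned by orbit sums of monomials, so $\dr_n$ is obtained by base change from the same ring over $\ZZ$.

For the vector representation $V_r$ of $\gl_r$ define the Weyl module
$$W(n)=\left(V_r^{\otimes n}\otimes S\right)^{\Sigma_n}\big/\,R_+\left(V_r^{\otimes n}\otimes S\right)^{\Sigma_n}.$$
Over the complex numbers this is the module $W(n\epsilon_1)$ of \cite{FL2}. For
$\eta=(\eta_1,\dots,\eta_r)$ with $|\eta|=n$ put $\Sigma_\eta=\prod_c\Sigma_{\eta_c}$. The subspace of weight
$\eta$ is
\begin{equation}\label{wt}
W(n)^\eta=S^{\Sigma_\eta}/R_+S^{\Sigma_\eta}.
\end{equation}
It is equal to $\dr_n^{\Sigma_\eta}$ when $p$ does not divide the order of $\Sigma_\eta$.

We treat two cases together, keeping the notation of Section~\ref{nota}.

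\medskip
\noindent {\bf Case I:} $p=0$ or $p>n$. We use the indices $0,1,\dots,n$, with $\zeta_0=0$ and $y_0=0$.
Every exponent $\lambda$ is called {\em admissible}.

\medskip
\noindent {\bf Case II:} $p=n$. We use the indices $1,\dots,n$. An exponent is {\em admissible} if one of its
entries is zero. For the other exponents $x^\lambda$ is divisible by $x_1\cdots x_n\in R_+$.
\medskip

For an admissible $\lambda$ let $j_0$ be the index with the smallest $\zeta_j$. For $j\ne j_0$ put
$$K_j=\{k\ |\ \zeta_k\ge\zeta_j\},\qquad M_j=\{l\ |\ \zeta_j-1<\zeta_l<\zeta_j\},$$
$$P_j(b)=\prod_{l\in M_j}(b-y_l),\qquad f_j=\sum_{k\in K_j}P_j(y_k).$$
The polynomials $f_j$ are close relatives of the relations in the cohomology of regular nilpotent Hessenberg
varieties \cite{AHHM}. The link between these varieties and $\dr_n$ in characteristic zero was found in \cite{CO}.

\subsection{Relations}

\begin{lmm}\label{lead}
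For $j\ne j_0$ the product $f_j\,x^\lambda$ lies in the span of the leading forms of $R_+S$.
\end{lmm}

\begin{proof}
For any $F\in S[a,b]$ we have $\sum_{k=1}^nF(x_k,y_k)\equiv nF(0,0)$ modulo $R_+S$.

Suppose that $\lambda_j=0$. Then every index belongs to $K_j$ or to $M_j$, so
$$f_j=\sum_{k=1}^nP_j(y_k)\equiv nP_j(0).$$
The right hand side is zero: in Case I because $0\in M_j$, and in Case II because $n=p$. So $f_j\in R_+S$.

Now suppose that $\lambda_j\ge1$. Write $K=K_j$ and $s=|K|$. Let $L$ be the set of indices in $\{1,\dots,n\}$
outside $K\cup M_j$. Take
$$F(a,b)=P_j(b)\sum_{i=1}^{s}(-1)^{i-1}a^i\,\sigma_{s-i}(x_{K\cup L}),$$
where $\sigma_i$ are the elementary symmetric polynomials. Then $F(0,0)=0$ and $F(x_k,y_k)=0$ for $k\in M_j$.
For $k\in K\cup L$ we have $F(x_k,y_k)=P_j(y_k)\,x_k\,\sigma_{s-1}(x_{(K\cup L)\setminus k})$. Therefore
$$\sum_{K'\subset K\cup L,\ |K'|=s}\ \Bigl(\prod_{k\in K'}x_k\Bigr)\sum_{k\in K'}P_j(y_k)\ \in\ R_+S.$$
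Multiply this by $x^\lambda/\prod_{k\in K}x_k$, which is a monomial since $\lambda_k\ge1$ for $k\in K$.
The term $K'=K$ gives $f_jx^\lambda$. The exponent of any other term is obtained from $\lambda$ by moving units from
distinct $k\in K$ to distinct $l\in L$. For such pairs $\zeta_k-\zeta_l>1$, so each move decreases
$\omega$ by $(*)$.
\end{proof}

\begin{lmm}\label{zero}
At a common zero of the polynomials $f_j$, $j\ne j_0$, all $y_k$ are equal to $y_{j_0}$.
\end{lmm}

\begin{proof}
Let $v_j$ be the vector with entries $P_j(y_k)$ for $k\in K_j$ and zeros elsewhere. The sum of its entries is
$f_j=0$. We claim that for any function $\psi:\kk\to\kk$ with $\psi(y_{j_0})=0$ the vector $(\psi(y_k))$ is a
linear combination of the $v_j$.

We go through the indices $j\ne j_0$ in the order of increasing $\zeta_j$. Before the step $j$ the remainder
will vanish outside $K_j$, and on $M_j\cup K_j$ it will have the form $\psi'(y_k)$ for some function $\psi'$.
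This is true before the first step.

If $P_j(y_j)=0$, then $y_j=y_l$ for some $l\in M_j$, so the $j$-th entry of the remainder is already zero.
Otherwise we kill this entry by subtracting a multiple of $v_j$. On $M_j\cup K_j$ the vector $v_j$ is given by the
function $P_j$. The sets $M_j\cup K_j$ decrease as $\zeta_j$ grows. So both properties persist, and the claim follows.

Hence $\sum_k\psi(y_k)=0$. Take for $\psi$ the indicator function of a value different from $y_{j_0}$. We see
that the multiplicity of this value among the $y_k$ is zero in $\kk$. If $p>0$, then in both cases there are fewer than
$p$ indices other than $j_0$. So the multiplicity is zero.
\end{proof}

\subsection{Relation with labeled trees}
Put $[k]=1+t+\dots+t^{k-1}$, so that $[0]=0$. Introduce the series
\begin{equation}\label{ser}
h_{\rm I}=\sum_\lambda q^{|\lambda|}\prod_{j\ne j_0}\bigl[|M_j|\bigr],\qquad\qquad
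h_{\rm II}=[n]\sum_\lambda q^{|\lambda|}\prod_{j\ne j_0}\bigl[|M_j|\bigr].
\end{equation}
The first sum is taken in the conventions of Case I and the second one in those of Case II, both over the admissible exponents.

\begin{prp}\label{upper}
The Hilbert series of $\dr_n$ is bounded coefficientwise by $h_{\rm I}$ in Case I and by $h_{\rm II}$ in Case II.
At $q=t=1$ these series are equal to $(n+1)^{n-1}$ and $n^n$ respectively.
\end{prp}

\begin{proof}
Let $\mathfrak a_\lambda\subset\kk[y]$ be the ideal generated by the $f_j$, $j\ne j_0$, and in Case II also by
$y_1\cdots y_n\in R_+$. By Lemma~\ref{lead} the associated graded space of $\dr_n$ is a quotient of
$\bigoplus_\lambda(\kk[y]/\mathfrak a_\lambda)\,x^\lambda$, where the sum is over the admissible exponents.

If some $M_j$ is empty, then $f_j=|K_j|$ is a non-zero constant and the summand vanishes. Otherwise
$\mathfrak a_\lambda$ has $n$ homogeneous generators of positive degrees. By Lemma~\ref{zero} their only common zero
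is the origin, so they form a regular sequence. As $\deg f_j=|M_j|$, we obtain the bounds \eqref{ser}.

The product $\prod_j|M_j|$ counts the ways to choose a parent in $M_j$ for each $j\ne j_0$. Such a choice
is a tree with root $j_0$. Conversely, a rooted tree determines $\lambda$. Indeed, the position $\zeta_{j_0}$ of the root is
prescribed, and if $l$ is the parent of $j$, then $\zeta_j$ is the only element of $\theta_j+\ZZ$ between
$\zeta_l$ and $\zeta_l+1$. In Case I we get all trees on $\{0,\dots,n\}$ with root $0$, and their number is $(n+1)^{n-1}$.
In Case II we get all rooted trees on $\{1,\dots,n\}$, and their number is $n^{n-1}$.
\end{proof}

\subsection{Deformation at a root of unity}
For the lower bound we follow the idea of \cite{FL2}. We deform the plane to a noncommutative algebra and take a
cyclic module generated by a wedge product. The point is that a root of unity of order $p^k$ becomes $1$ modulo $p$.

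\begin{prp}\label{lower}
Let $n>1$ be a power of $p$. Then $\dr_n$ has a quotient of dimension $n^n$. As a $\Sigma_n$-module this quotient is the
reduction of a lattice in the representation $U^{\otimes n}\otimes\sgn$, where $U$ is an $n$-dimensional space in characteristic zero.
\end{prp}

\begin{proof}
It is enough to work over $\FF_p$. Let $\varepsilon$ be a primitive $n$-th root of unity. The ring
$O=\ZZ_{(p)}[\varepsilon]$ is a discrete valuation ring with uniformizer $\varpi=1-\varepsilon$ and residue field $\FF_p$.

On $U_O=O[z]/(z^n-1)$ consider the operators $Xf(z)=zf(z)$ and $Yf(z)=f(\varepsilon z)$. They satisfy
$YX=\varepsilon XY$ and $X^n=Y^n=1$. They generate an $O$-algebra $B$ with basis $X^iY^j$, $0\le i,j<n$. Over
$\QQ(\varepsilon)$ it becomes the full matrix algebra of $U=U_O\otimes\QQ$. On the other hand,
$$B/\varpi B=\FF_p[x,y]/(x^n,y^n),\qquad x=X-1,\quad y=Y-1 .$$

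Let $\delta=\alt(1\otimes z\otimes\dots\otimes z^{n-1})$. It generates the $O$-module of antisymmetric tensors in
$U_O^{\otimes n}$. Then $\Lambda=B^{\otimes n}\delta$ is a $\Sigma_n$-stable lattice in $U^{\otimes n}$. So
$\Lambda/\varpi\Lambda$ is a cyclic $S$-module of dimension $n^n$, on which all $x_i$ and $y_i$ are nilpotent.

Any orbit sum of monomials in $S$ lifts to a $\Sigma_n$-invariant element of $B^{\otimes n}$, and such an element
preserves $O\delta$. Hence each element of $R_+$ multiplies the cyclic vector of $\Lambda/\varpi\Lambda$ by a scalar.
This scalar is zero by nilpotence. So we have a surjection $\dr_n\to\Lambda/\varpi\Lambda$. It is equivariant up to
the sign character, by which $\delta$ transforms.
\end{proof}

\subsection{Characters}

\begin{thm}\label{coinv}
\begin{enumerate}
\item If $p>n$, then $\dr_n$ has dimension $(n+1)^{n-1}$ and Hilbert series $h_{\rm I}$, as in characteristic zero.
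\item If $p=n$, then $\dr_n$ has dimension $n^n$ and Hilbert series $h_{\rm II}$.
\end{enumerate}
\end{thm}

\begin{proof}
In characteristic zero $\dim\dr_n\ge(n+1)^{n-1}$; see \cite{H2}, or \cite{FL2} for a short proof by deformation.
The dimension cannot drop under reduction modulo $p$. So (i) follows from Proposition~\ref{upper}.
Statement (ii) follows from Propositions~\ref{upper} and~\ref{lower}.
\end{proof}

\begin{crl}
For $p>n$ the Weyl module $W(n)$ has the same character as in characteristic zero. For $p=n$ we have
$$\dim W(p)^\eta=\prod_{c=1}^r\binom{p}{\eta_c},\qquad\qquad \dim W(p)=\binom{rp}{p}.$$
\end{crl}

\begin{proof}
For $p>n$, Theorem~\ref{coinv} shows that the ring of coinvariants over $\ZZ$ has no $p$-torsion, and the order of
$\Sigma_n$ is prime to $p$. So the statement follows from \eqref{wt}.

Let $p=n$. If some $\eta_c=p$, then \eqref{wt} is $R/R_+$, of dimension one. Otherwise the order of $\Sigma_\eta$ is prime
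to $p$. By Theorem~\ref{coinv} the quotient in Proposition~\ref{lower} is the whole of $\dr_n$. So the space \eqref{wt} has the
dimension of $\bigotimes_c\bigwedge^{\eta_c}U$. Summing over $\eta$ we get $\binom{rp}{p}$.
\end{proof}

For example, for $r=p=2$ the module $W(2)$ has dimension $6$ instead of the Catalan number $5$. Here $\dr_2$
has the basis $1$, $x_1$, $y_1$, $x_1y_1$, and the last element is $2$-torsion over $\ZZ$.

The series $h_{\rm I}$ is the formula of Haglund and Loehr \cite{HL} for parking functions. We obtain $h_{\rm II}$ from
it by multiplying the part where $\lambda$ has exactly $k$ zero entries by $[n]/[k]$. By Sergel's proof \cite{Se} of the
square paths conjecture \cite{LW}, the result is the Hilbert series associated with $(-1)^{n-1}\nabla\mathbf p_n$, where
$\mathbf p_n$ is the power sum symmetric function. So for prime $n$ the square paths count an actual ring, which lives in
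characteristic $n$. Proposition~\ref{lower} suggests that this is not limited to primes.

\begin{cnj}
If $n$ is a power of $p$, then $\dr_n$ has dimension $n^n$ and Hilbert series $h_{\rm II}$.
\end{cnj}

\end{document}
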